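# Metric embeddings into distorted subsets of cubes and grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a metric space $M$. We study the distortion needed to embed all $N$-point subsets of $L_p$ into $M$. For $p=1$, Bourgain–Milman–Wolfson showed that this distortion either equals $1$ for all $N$, or grows at least like $(\log N)^\beta$ for some $\beta>0$ depending on $M$. Mendel asked whether, in the second case, it can be $O((\log N)^\beta)$ with $\beta<1/2$. We show that it cannot: it is always at least $(\log N)^{1/2-o(1)}$. Hilbert space shows that the exponent $1/2$ is optimal.

In Ramsey terms, the smallest subset of $L_1$ all of whose $\alpha$-distorted images contain an almost isometric cube of a given dimension has $\exp(\alpha^{2+o(1)})$ points.

Regarding $1<p<\infty$, we prove that the distortion either equals $1$ for all $N$ or is at least a power of $\log N$. This answers a second question of Mendel.

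## 1. Introduction

Some geometric patterns cannot be destroyed by a moderate change of the ambient space. Karamanlis–Kravaris [KK26] proved a quantitative result of this kind for the deletion of points: a dense subset of a Hamming cube contains almost isometric copies of cubes of polynomially smaller dimension. One can also keep all the points and change the distances. Here the classical result is due to Bourgain–Milman–Wolfson [BMW86]: any bi-Lipschitz image of a large enough cube contains an almost isometric copy of a prescribed smaller cube. Consequently, a metric space which misses one finite subset of $L_1$, however narrowly, must distort some others very badly.

This paper concerns the quantitative form of that phenomenon. **If a metric space misses one finite subset of $L_p$, how badly must it distort the $N$-point subsets of $L_p$?**

Write $Q_k=(\{0,1\}^k,\|\cdot\|_1)$, and let $c_M(X)$ be the infimal distortion of an embedding of $X$ into $M$ (see Section 2). **We denote by $\mathrm{Dist}_p(M,N)$** the supremum of $c_M(X)$ over all $X\subset L_p$ with $|X|\le N$.

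The theorem of [BMW86] implies that either $\mathrm{Dist}_1(M,N)=1$ for all $N$, or $\mathrm{Dist}_1(M,N)\ge(\log N)^\beta$ for some $\beta=\beta(M)>0$ and all large $N$. The systematic study of such *metric dichotomies* goes back to Matoušek [Mat92] and to Arora et al. [ALNRRV12]. In his 2007 survey, Mendel [Men07, Question 1] asked whether some $M$ and some $\beta<1/2$ satisfy
$$1<\mathrm{Dist}_1(M,N)=O((\log N)^\beta),$$
and, if so, whether every $\beta>0$ is possible. The answer is negative.

> **Theorem 1.1 (Main theorem).** There are subsets $\mathcal D_N$ of Hamming cubes, with $|\mathcal D_N|\le N$, such that every metric space $M$ satisfies exactly one of the following.
>
> 1. $\mathrm{Dist}_1(M,N)=1$ for all $N$.
> 2. For every $\beta<1/2$ and all sufficiently large $N$,
> $$\mathrm{Dist}_1(M,N)\ge c_M(\mathcal D_N)\ge(\log N)^\beta .$$

The exponent is optimal. Arora–Lee–Naor [ALN08] embedded every $N$-point subset of $L_1$ into Hilbert space with distortion $O(\sqrt{\log N}\log\log N)$, and Chang–Naor–Ren [CNR24] improved this to $O(\sqrt{\log N})$. Together with Dvoretzky's theorem, this determines the exponent for all infinite-dimensional Banach spaces $Y$. If $Y$ has trivial type then $\mathrm{Dist}_1(Y,N)=1$, and otherwise
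$$(\log N)^{1/2-o(1)}\le \mathrm{Dist}_1(Y,N)\le O(\sqrt{\log N}).$$
The $o(1)$ term depends on the target. It comes from a compactness argument and we do not estimate it.

The standard subsets of $L_1$ with Euclidean distortion of order $\sqrt{\log N}$ cannot serve as $\mathcal D_N$. The cube on $N$ points embeds into $\ell_r$ with distortion at most $(\log N)^{1-1/r}$. The diamond and Laakso graphs embed into $\ell_s$, $s\ge2$, with distortion $O((\log N)^{1/s})$ [Rao99, GKL03]. So all of them embed with a tiny exponent into the uniformly convex space $\ell_r\oplus_2\ell_s$, when $r$ is close to $1$ and $s$ is large.

### 1.1. Metric embeddings of cubes into distorted subsets of $L_1$

Fix $k\in\mathbb N$, $\varepsilon>0$ and $\alpha\ge1$. **We denote by $\mathrm{Host}(1+\varepsilon,\alpha,k)$** the least size of a set $X\subset L_1$ such that every image of $X$ under a map of distortion at most $\alpha$, in any metric space, contains a copy of $Q_k$ of distortion at most $1+\varepsilon$.

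> **Theorem 1.2 (Cubes inside distorted subsets of $L_1$).** For fixed $k\ge2$ and $0<\varepsilon<\sqrt2-1$, as $\alpha\to\infty$,
> $$\exp(\Omega(\alpha^2))\le \mathrm{Host}(1+\varepsilon,\alpha,k)\le\exp(\alpha^{2+o(1)}).$$

The exponent depends neither on $k$ nor on $\varepsilon$. Whole cubes, which are the hosts used in [BMW86], are much less efficient. The metric $\|x-y\|_1^{1-\theta}$ distorts $Q_n$ by $n^\theta$, and by the triangle inequality it contains no copy of $Q_k$ of distortion below $k^\theta$. Hence $Q_n$ can be a host only if $n\ge\alpha^{\log k/\log(1+\varepsilon)}$.

### 1.2. A quantitative dichotomy for subsets of $L_p$

Matoušek [Mat92] proved for every $p$ that $\mathrm{Dist}_p(M,\cdot)$ is either identically $1$ or unbounded. A power of $\log N$ was obtained for $p=1$ in [BMW86], and for $p=\infty$ by Mendel–Naor [MN08]. Both proofs use a submultiplicative metric inequality tailored to the endpoint. Mendel [Men07, Question 4] asked for a substantial quantitative dichotomy for the other values of $p$.

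> **Theorem 1.3 (Dichotomy for subsets of $L_p$).** Let $1\le p<\infty$ and let $M$ be a metric space. Either $\mathrm{Dist}_p(M,N)=1$ for all $N$, or there is $\beta>0$ such that
> $$\mathrm{Dist}_p(M,N)\ge(\log N)^\beta\qquad\text{for all sufficiently large }N.$$

For $p\ne2$ a power of $\log N$ is the right form of the bound. Indeed, Hilbert space falls under the second alternative and has $\mathrm{Dist}_p(\ell_2,N)=O(\log N)$ by [Bou85]. We do not claim sharpness for $p=2$.

### 1.3. The ideas behind the proofs

Our proofs resemble the two-stage scheme of [KK26]. There, one first finds a rigid *block copy* of a test space inside a thin neighborhood of the given set. Then one moves the copy back, at a cost much smaller than its rescaling. As in [KK26], BMW type then turns such copies into distortion bounds.

For Theorem 1.1 we use block copies across scales. We build the neighborhoods explicitly, using as few points as we can. On the block copies we apply Pisier's $K$-convexity theorem [Pis82] in place of the type inequality itself. The type of the target then affects only a constant, and no longer the exponent. Averaging over almost invariant boxes is borrowed from proofs of Bourgain's discretization theorem [JMS09, GNS12]. The passage from invariant metrics to norms is the stable norm construction (see [Bur92]).

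For Theorem 1.3 the neighborhoods come from concentration of measure, as they do in [KK26]. The random blocks are modeled on proofs of Krivine's theorem [Kri76, Lem81], in particular on the use of concentration by Amir–Milman [AM80, AM85]. The choice of scale is a coarse metric differentiation argument in the spirit of [Mat92, EFW12, AS14].

### 1.4. Paper organization

Section 2 fixes notation and states the results that we quote. Section 3 proves a $K$-convexity inequality for metrics on a grid. Section 4 constructs the sets in Theorem 1.1, and Section 5 bounds their distortion. Section 6, which does not use Sections 3–5, proves Theorem 1.3. Section 7 proves Theorem 1.2, and Section 8 lists some questions.

## 2. Notation and quoted results

Logarithms are in base $2$, and $[k]=\{1,\dots,k\}$. For a random variable $\xi$ we write $\|\xi\|_{L_p}=(\mathbb E|\xi|^p)^{1/p}$. Sums of sets are Minkowski sums.

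A map $f:X\to M$ has **distortion** at most $\alpha$ if, after multiplying the metric of $M$ by a suitable positive constant,
$$\alpha^{-1}d_X(x,y)\le d_M(f(x),f(y))\le d_X(x,y)\qquad(x,y\in X).$$
The infimum of such $\alpha$ over all $f$ is $c_M(X)\in[1,\infty]$.

> **Definition 2.1.** Let $1<r\le2$ and $T\ge1$. A pseudometric space $(M,d)$ has **BMW type $r$ with constant $T$** if for all $k$ and all $g:Q_k\to M$,
> $$\mathbb E_x\, d(g(x),g(x\oplus\mathbf 1))^2\le T^2k^{2/r-1}\sum_{i=1}^k\mathbb E_x\, d(g(x),g(x\oplus e_i))^2 .$$
> Here $x$ is uniform in $Q_k$ and $\oplus$ is addition modulo $2$. We write $\mathcal M(r,T)$ for the class of these spaces.

The inequality is linear in $d^2$ and involves finitely many points at a time. Hence $\mathcal M(r,T)$ is closed under pullbacks, rescalings, pointwise limits, root mean squares of pseudometrics, and $\ell_2$-sums. The class grows as $r$ decreases and $T$ increases. Every $M\in\mathcal M(r,T)$ has $c_M(Q_k)\ge k^{1-1/r}/T$.

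> **Theorem 2.2 (Bourgain–Milman–Wolfson [BMW86, Theorem 2.6]).** **If** a metric space $M$ has $c_M(Q_k)>1$ for some $k$, **then** $M\in\mathcal M(r,T)$ for some $r>1$ and $T\geq 1$.

> **Theorem 2.3 (Pisier [Pis82]).** **If** a Banach space $Y$ does not contain the spaces $\ell_1^k$ with uniformly bounded distortion, **then** there is $K<\infty$ such that for all $m$ and all $(y_\omega)_{\omega\in\{-1,1\}^m}\subset Y$,
> $$\mathbb E_\sigma\big\|\mathbb E_\omega\langle\sigma,\omega\rangle y_\omega\big\|^2\le K^2\,\mathbb E_\omega\|y_\omega\|^2 .$$
> Here $\sigma$ and $\omega$ are uniform in $\{-1,1\}^m$.

> **Theorem 2.4 (Concentration in product spaces [Tal95, Proposition 2.1.1]).** Let $A$ have probability at least $1/2$ in the $n$-th power of a probability space. The points at Hamming distance at least $t$ from $A$ have probability at most $2e^{-t^2/n}$.

## 3. A $K$-convexity inequality for almost invariant metrics on grids

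In Sections 3–5 we fix $r>1$ and $T\ge1$. For an integer $m\ge2$ put
$$\Omega=\{-1,1\}^m,\qquad b=|\Omega|=2^m .$$
Let $(e_\omega)_{\omega\in\Omega}$ be the standard basis of $\mathbb Z^\Omega$. Define $\chi_1,\dots,\chi_m\in\mathbb Z^\Omega$ by $\chi_i(\omega)=\omega_i$, and for $\sigma\in\Omega$ let
$$a_\sigma=\sum_{i=1}^m\sigma_i\chi_i=\sum_{\omega\in\Omega}\langle\sigma,\omega\rangle e_\omega .$$
A sum of $m$ independent signs has second moment $m$ and fourth moment at most $3m^2$. By Hölder's inequality its first absolute moment is at least $\sqrt{m/3}$. Thus
$$\|a_\sigma\|_1\ge b\sqrt m/2. \tag{3.1}$$

The vectors $a_\sigma$ span only $m$ dimensions. Nevertheless, every seminorm of nontrivial type shortens them, on average, by a factor of order $\sqrt m$ relative to the basis vectors.

> **Lemma 3.1 (The linear inequality).** There is $\kappa=\kappa(r,T)\ge1$, independent of $m$, such that every seminorm on $\mathbb R^\Omega$ whose pseudometric lies in $\mathcal M(r,T)$ satisfies
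> $$\mathbb E_\sigma\|a_\sigma\|^2\le\kappa^2b^2\,\mathbb E_\omega\|e_\omega\|^2 .$$

*Proof.* Otherwise, for each $i\in\mathbb N$ there are an $m$ and a seminorm violating the inequality with $\kappa=i$. Dividing by the null space gives a normed space $Y_i\in\mathcal M(r,T)$. The $\ell_2$-sum $Y$ of the spaces $Y_i$ also lies in $\mathcal M(r,T)$. Hence $c_Y(Q_k)\to\infty$, and $Y$ does not contain the spaces $\ell_1^k$ uniformly. Since $a_\sigma=b\,\mathbb E_\omega\langle\sigma,\omega\rangle e_\omega$, Theorem 2.3 gives a contradiction once $i>K$. ∎

Our targets have no linear structure. The next proposition shows that approximate translation invariance on a fixed finite grid is enough.

> **Proposition 3.2 (The inequality on a grid).** There is $L=L(r,T,m)\in\mathbb N$ with the following property. Let $G=\{-mL,\dots,mL\}^\Omega$, let $(G,\rho)\in\mathcal M(r,T)$, and let $A>0$. **If**
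>
> (a) $|\rho(y,y')-\rho(0,y'-y)|\le A/L$ whenever $y,\,y',\,y'-y\in G$, and
>
> (b) $\mathbb E_\omega\,\rho(0,e_\omega)^2\le A^2$,
>
> **then** $\mathbb E_\sigma\,\rho(0,La_\sigma)^2\le(2\kappa bLA)^2$.

*Proof.* By rescaling we may take $A=1$. Suppose that for each $i$ there is a counterexample $\rho_i$ with $L=L_i:=i!$.

**Step 1: An invariant limit.** By (b), $\rho_i(0,e_\omega)\le\sqrt b$. By (a), every edge of the grid then has $\rho_i$-length at most $\sqrt b+1$, so
$$\rho_i(y,y')\le(\sqrt b+1)\|y-y'\|_1 .$$
The grids exhaust $\mathbb Z^\Omega$, so a subsequence of $(\rho_i)$ converges pointwise to a pseudometric $\rho$ on $\mathbb Z^\Omega$. The limit lies in $\mathcal M(r,T)$, satisfies (b), and is translation invariant by (a).

**Step 2: The directions $a_\sigma$ stay long.** Fix $h\in\mathbb N$ and let $i\ge h$. Cut the segment from $0$ to $L_ia_\sigma$ into $L_i/h$ equal pieces. By (a),
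$$\rho_i(0,L_ia_\sigma)\le\frac{L_i}{h}\Big(\rho_i(0,ha_\sigma)+\frac1{L_i}\Big).$$
Take the root mean square over $\sigma$, use that $\rho_i$ is a counterexample, and pass to the limit. This gives
$$\mathbb E_\sigma\,\rho(0,ha_\sigma)^2\ge(2\kappa bh)^2\qquad\text{for all }h\in\mathbb N. \tag{3.2}$$

**Step 3: The stable seminorm.** For $y\in\mathbb Z^\Omega$ the sequence $h\mapsto\rho(0,hy)$ is subadditive. Hence
$$\|y\|:=\lim_{h\to\infty}\frac{\rho(0,hy)}{h}$$
exists and is at most $\rho(0,y)$. This function is subadditive, satisfies $\|sy\|=|s|\,\|y\|$ for $s\in\mathbb Z$, and is at most $\sqrt b\,\|y\|_1$. It therefore extends to a seminorm on $\mathbb Q^\Omega$ by homogeneity, and then to $\mathbb R^\Omega$ by continuity.

On $\mathbb Z^\Omega$ its pseudometric is the pointwise limit of $\rho(hy,hy')/h$, so it lies in $\mathcal M(r,T)$. By homogeneity and continuity the same holds on $\mathbb R^\Omega$. Now $\mathbb E_\omega\|e_\omega\|^2\le1$, while (3.2) gives $\mathbb E_\sigma\|a_\sigma\|^2\ge4\kappa^2b^2$. This contradicts Lemma 3.1. ∎

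## 4. A small set with block copies at every scale

We want to use Proposition 3.2 once for each factor of $a_{\sigma^1}\otimes\cdots\otimes a_{\sigma^k}$. These vectors span $m^k$ dimensions, but they lie in a space of dimension $b^k$. A full grid in that space has far too many points.

So we start from a box in their span. We split the coordinates into $b$ blocks and thicken the box slightly, by letting each block move on its own. We then repeat this inside each block, at a much smaller scale. The set stays small because each of its points is thickened along only one nested sequence of blocks.

### 4.1. The construction

Fix integers $k\ge1$ and $q\ge2$. We work in $\mathbb Z^{\Omega^k}=(\mathbb Z^\Omega)^{\otimes k}$ with the $\ell_1$ norm, which is multiplicative on tensor products. Put
$$V=(mb)^k,\qquad \ell_j=q^{2(k-j)}\quad(0\le j\le k).$$

A **word** is an element $w=(\omega^1,\dots,\omega^j)\in\Omega^j$ with $0\le j\le k$. We write $|w|=j$ and $e_w=e_{\omega^1}\otimes\cdots\otimes e_{\omega^j}$. For $R\in\mathbb N$, let $\mathrm{Box}_w(R)$ be the set of linear combinations of the $m^{k-j}$ vectors
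$$e_w\otimes\chi_{i_{j+1}}\otimes\cdots\otimes\chi_{i_k}\qquad(i_{j+1},\dots,i_k\in[m])$$
with coefficients in $\{-R,\dots,R\}$. Each of these vectors has norm $b^{k-j}$. Therefore
$$\|y\|_1\le RV\qquad\text{if } y\in \mathrm{Box}_w(R),\ \text{ or if }|w|<k\text{ and } y\in\sum_{\omega\in\Omega}\mathrm{Box}_{w\omega}(R). \tag{4.1}$$

Define sets of words recursively by
$$\mathcal S(\varnothing)=\{\varnothing\},\qquad \mathcal S(w\omega)=\mathcal S(w)\cup\{w\omega':\omega'\in\Omega\}.$$
Then $\mathcal S(w)$ contains every prefix of $w$, and **$\mathcal S(w\omega)$ does not depend on the last letter $\omega$**.

> **Definition 4.1.** For a word $w$ and $t\in\mathbb N$, let
> $$\mathcal B_w(t)=\sum_{u\in\mathcal S(w)}\mathrm{Box}_u(t\,\ell_{|u|}),\qquad\text{and let}\qquad \mathcal D=\bigcup_{w\in\Omega^k}\mathcal B_w(2q).$$

Every box contains $0$, so $\mathcal B_w(2q)\subset\mathcal D$ for shorter words as well. Writing coordinates in unary shows that $\mathcal D$ is isometric to a subset of a Hamming cube.

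> **Lemma 4.2 (The size of $\mathcal D$).** $\log|\mathcal D|\le13\,bk\,m^k\log q$.

*Proof.* The number of coefficients describing an element of $\mathcal B_w(t)$ is at most
$$m^k+b(m^{k-1}+\dots+1)\le2bm^k\le2V. \tag{4.2}$$
For $t=2q$, each coefficient takes at most $4q^{2k+1}+1\le q^{6k}$ values. There are $b^k=2^{mk}$ words of length $k$. Thus $\log|\mathcal D|\le mk+12\,bk\,m^k\log q$. ∎

### 4.2. Random base points

For each word $u$, let $U_u$ be a random element of $\mathrm{Box}_u(q\ell_{|u|})$. All coefficients, for all $u$, are chosen uniformly and independently. Put
$$X_w=\sum_{u\in\mathcal S(w)}U_u\ \in\ \mathcal B_w(q).$$
Note that $X_{w\omega}$ is the same point for all $\omega\in\Omega$.

> **Lemma 4.3 (Small perturbation error and almost invariance).** Let $d$ be a pseudometric on $\mathcal D$ with $d(x,y)\le\|x-y\|_1$.
>
> (i) **If** $|w|=j<k$, **then** $\|X_{w\omega}-X_w\|_1\le\ell_jV/q$.
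>
> (ii) **If** $t\le q$, $y\in\mathcal B_w(t)$, and both $h$ and $y+h$ lie in $\mathcal B_w(q)$, **then**
> $$\big|\mathbb E\,d(X_w+y,X_w+y+h)^2-\mathbb E\,d(X_w,X_w+h)^2\big|\le\frac{tV}{q}\|h\|_1^2 .$$

*Proof.* (i) The difference is $\sum_{\omega'}U_{w\omega'}$. By (4.1) its norm is at most $q\ell_{j+1}V=\ell_jV/q$.

(ii) All four points lie in $\mathcal B_w(2q)\subset\mathcal D$. Shifting a uniform element of $\{-q\ell,\dots,q\ell\}$ by an integer of modulus at most $t\ell$ changes its law by at most $t/(2q)$ in total variation. By (4.2), the laws of $X_w+y$ and $X_w$ are therefore within $tV/q$ in total variation.

Apply this to the function of $x$ which equals $d(x,x+h)^2$ when $x,x+h\in\mathcal D$, and equals $0$ otherwise. Its values lie in $[0,\|h\|_1^2]$. ∎

## 5. Lower bound for subsets of $L_1$ (via iterated block copies)

Let $L$ be given by Proposition 3.2, and construct $\mathcal D$ with
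$$q=m^3L^5V^3. \tag{5.1}$$
Let $d$ be a pseudometric on $\mathcal D$ which lies in $\mathcal M(r,T)$ and satisfies $d(x,y)\le\|x-y\|_1$.

Choose $\omega^1,\dots,\omega^k,\sigma^1,\dots,\sigma^k\in\Omega$ uniformly, independently of each other and of the variables $U_u$. For $0\le j\le k$ put
$$w_j=(\omega^1,\dots,\omega^j),\qquad Z_j=X_{w_j},\qquad v_j=e_{w_j}\otimes a_{\sigma^{j+1}}\otimes\cdots\otimes a_{\sigma^k}.$$
Expanding the tensor product shows that $v_j\in\mathrm{Box}_{w_j}(1)$. In particular $\|v_j\|_1\le V$ and $Z_j+\ell_jv_j\in\mathcal D$. We track the average speed of $d$ in direction $v_j$ at scale $\ell_j$:
$$E_j=\frac1{\ell_j}\big\|d(Z_j,Z_j+\ell_jv_j)\big\|_{L_2}.$$

By (3.1), $\|v_j\|_1\ge(b\sqrt m/2)\|v_{j+1}\|_1$. The next proposition shows that for $d$ the factor $\sqrt m$ is lost at each step.

> **Proposition 5.1 (The inductive step).** For $0\le j<k$ we have $E_j\le3\kappa b\,\max\{E_{j+1},1\}$.

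*Proof.* Write $A=\max\{E_{j+1},1\}$ and $Z=Z_{j+1}$. We always apply Lemma 4.3(ii) conditionally on the $\omega$'s and $\sigma$'s, with $w=w_{j+1}$.

**Step 1: A random block copy of the grid.** Define the random linear map
$$\iota(y)=\ell_{j+1}\;e_{w_j}\otimes y\otimes a_{\sigma^{j+2}}\otimes\cdots\otimes a_{\sigma^k}\qquad(y\in\mathbb Z^\Omega).$$
It sends the basis vectors to disjointly supported vectors of equal norm. For $y$ in the grid $G$ of Proposition 3.2,
$$\iota(y)\in\sum_{\omega\in\Omega}\mathrm{Box}_{w_j\omega}(mL\,\ell_{j+1})\subset\mathcal B_{w_{j+1}}(mL),\qquad \|\iota(y)\|_1\le mLV\ell_{j+1}.$$
Since $mL\le q$, the block copy $Z+\iota(G)$ lies in $\mathcal D$. Define
$$\rho(y,y')=\frac1{\ell_{j+1}}\big\|d(Z+\iota(y),Z+\iota(y'))\big\|_{L_2}\qquad(y,y'\in G).$$
This is a rescaled root mean square of pullbacks of $d$, so $(G,\rho)\in\mathcal M(r,T)$.

**Step 2: Applying the inequality on the grid.** Let $y,\,y',\,y'-y\in G$. Lemma 4.3(ii), with shift $\iota(y)$, increment $\iota(y'-y)$ and $t=mL$, gives
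$$|\rho(y,y')^2-\rho(0,y'-y)^2|\le\frac{(mLV)^3}{q}=\frac1{L^2}.$$
Since $|s-s'|^2\le|s^2-s'^2|$ for $s,s'\ge0$, and $A\ge1$, condition (a) holds.

Neither $Z$ nor $\iota$ depends on $\omega^{j+1}$ or on $\sigma^{j+1}$. Also $\iota(e_{\omega^{j+1}})=\ell_{j+1}v_{j+1}$. Hence $\mathbb E_\omega\,\rho(0,e_\omega)^2=E_{j+1}^2$, and condition (b) holds.

Put $h=\iota(La_{\sigma^{j+1}})=L\ell_{j+1}v_j$. By the same independence, Proposition 3.2 says that
$$\|d(Z,Z+h)\|_{L_2}\le2\kappa bA\cdot L\ell_{j+1}. \tag{5.2}$$

**Step 3: From a short segment to a long one.** The number $S=q^2/L$ is an integer, and $Sh=\ell_jv_j$. For integers $0\le s\le S$ we have
$$sh\in\mathrm{Box}_{w_j}(\ell_j)\subset\mathcal B_{w_{j+1}}(1).$$
Moreover $\|h\|_1\le L\ell_{j+1}V$. For $0\le s<S$, Lemma 4.3(ii) with $t=1$ and (5.2) give
$$\|d(Z+sh,Z+(s+1)h)\|_{L_2}\le L\ell_{j+1}\Big(2\kappa bA+\sqrt{V^3/q}\Big)\le L\ell_{j+1}\Big(2\kappa bA+\frac12\Big).$$
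Summing over $s$, we obtain
$$\|d(Z,Z+\ell_jv_j)\|_{L_2}\le\ell_j\Big(2\kappa bA+\frac12\Big).$$

**Step 4: Moving the segment back.** By Lemma 4.3(i), replacing $Z$ with $Z_j$ moves each endpoint by at most $\ell_jV/q\le\ell_j/4$. Hence $E_j\le2\kappa bA+1\le3\kappa bA$. ∎

Iterating the inductive step gives the following.

> **Theorem 5.2.** For all $r>1$, $T\ge1$ and $m\ge2$ there is $C\ge1$ with the following property. For every $k$ there is a subset $\mathcal D$ of a Hamming cube such that
> $$\log|\mathcal D|\le Ck^2m^k\qquad\text{and}\qquad c_M(\mathcal D)\ge\Big(\frac{\sqrt m}{6\kappa(r,T)}\Big)^k$$
> for every metric space $M\in\mathcal M(r,T)$.

*Proof.* The number $L$ does not depend on $k$, so (5.1) gives $\log q=O_{r,T,m}(k)$. The size bound follows from Lemma 4.2.

An embedding of $\mathcal D$ into $M$ of distortion at most $\alpha$ pulls back to a metric $d$ in $\mathcal M(r,T)$ with
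$$\alpha^{-1}\|x-y\|_1\le d(x,y)\le\|x-y\|_1 .$$
Since $v_k$ is a basis vector, $E_k\le1$. Proposition 5.1 then gives $E_0\le(3\kappa b)^k$. On the other hand, (3.1) gives $E_0\ge\alpha^{-1}(b\sqrt m/2)^k$. Comparing the two bounds finishes the proof. ∎

*Proof of Theorem 1.1.*

**Step 1: Fixed $r$, $T$ and $\beta$.** Let $0<\beta<\beta'<1/2$. Since $\kappa$ does not depend on $m$, we can fix $m$ with $\sqrt m/(6\kappa)\ge m^{\beta'}$. For large $N$, let $k$ be the largest integer with $Ck^2m^k\le\log N$. Then $k\le\log\log N$. Theorem 5.2 gives a set of at most $N$ points whose distortion in every $M\in\mathcal M(r,T)$ is at least
$$m^{k\beta'}\ge\Big(\frac{\log N}{Cm(k+1)^2}\Big)^{\beta'}\ge(\log N)^\beta ,$$
provided that $N\ge N_0(r,T,\beta)$.

**Step 2: One sequence for all targets.** Apply Step 1 with
$$(r,T,\beta)=\Big(1+\frac1i,\ i,\ \frac12-\frac1{4i}\Big),\qquad i=1,2,\dots,$$
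and choose increasing thresholds $N_1<N_2<\cdots$. For $N_i\le N<N_{i+1}$, let $\mathcal D_N$ be the set given by the $i$-th triple. For $N<N_1$, let it be a single point.

If $c_M(Q_k)=1$ for all $k$, then the first alternative holds, because every finite subset of $L_1$ embeds into Hamming cubes with distortion arbitrarily close to $1$. Otherwise Theorem 2.2 places $M$ in $\mathcal M(1+1/i,\,i)$ for all large $i$, and the second alternative holds. ∎

## 6. Lower bound for subsets of $L_p$ (via concentration of measure)

We now prove Theorem 1.3. The notation of Sections 3–5 is no longer in force.

Suppose that $c_M(F)>1$ for some finite $F\subset L_p$. After approximating by simple functions and translating, we may assume that $0\in F\subset\ell_p^k$. Fix $0<\varepsilon<1$ with $c_M(F)>1+\varepsilon$, and let $\mathcal A=(F-F)\setminus\{0\}$. Implied constants in this section may depend on $F$, $p$ and $\varepsilon$.

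We place a random block copy of $F$ inside a large grid. At a suitable scale, the distorted length of a segment hardly depends on its position. By concentration, it hardly depends on the random blocks either. The blocks are designed so that each direction of $F$ is nearly a sum of random copies of any other. The triangle inequality then forces all directions to be stretched almost equally.

### 6.1. Random blocks

> **Lemma 6.1 (Each direction is nearly a sum of copies of any other).** There is $0<\gamma\le1/2$ such that for every large $B$ there is a random vector $\Theta\in\mathbb R^k$, with at most one nonzero coordinate, for which the variables $\theta_a=\langle a,\Theta\rangle$ satisfy the following.
>
> (i) For $a\in\mathcal A$ we have $\|\theta_a\|_{L_p}=\|a\|_p$ and $|\theta_a|=O(B^2)$.
>
> (ii) Let $a,a'\in\mathcal A$, let $q\ge B$ be an integer, and let $S=\lceil(1+\varepsilon)q\|a'\|_p/\|a\|_p\rceil$. One can couple a copy $\theta'$ of $\theta_{a'}$ with copies $\theta^1,\dots,\theta^S$ of $\theta_a$ so that
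> $$\Big\|\theta'-\frac1q\sum_{i=1}^S\theta^i\Big\|_{L_p}=O(B^{-\gamma}).$$

*Proof.*

**Step 1: The distribution.** Let $\lambda_*$ be the least nonzero value of $|a_s|^p/\|a\|_p^p$ over $a\in\mathcal A$ and $s\in[k]$. Choose $0<\gamma\le1/2$ with $\lambda_*^{-2\gamma}\le1+\varepsilon$, and put
$$\varphi(t)=t^{-1/p}\min\{t,1/t\}^\gamma\qquad(t>0).$$
For $\lambda_*\le\lambda\le1$ and $H\ge1$ we have
$$\lambda_*^{\gamma}\le\frac{\lambda^{1/p}\varphi(\lambda t)}{\varphi(t)}\le\lambda_*^{-\gamma},\qquad \int_{(0,1/H)\cup(H,\infty)}\varphi^p=\frac{2H^{-\gamma p}}{\gamma p}. \tag{6.1}$$
Let $(s,t)$ be uniform in $[k]\times(0,B)$, and let $\xi$ be an independent uniform sign. Put
$$\Theta=c\,\xi\,\varphi(t)\,\mathbf 1_{\{t\ge1/B\}}\,e_s,\qquad c^p=\frac{kB}{\int_{1/B}^B\varphi^p}=O(B).$$
The choice of $c$ gives $\|\theta_a\|_{L_p}=\|a\|_p$. Since $\varphi(t)\le B^{1/p}$ for $t\ge1/B$, part (i) follows.

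**Step 2: Coupling the moduli.** Let $t_0$ be uniform in $(0,kB)$, and write $\lambda_s=|a_s|^p/\|a\|_p^p$. Generate $(s,t)$ as follows.

- If $t_0<B$, choose $s$ with probability $\lambda_s$ and put $t=\lambda_st_0$.
- Otherwise choose $(s,t)$ uniformly from $\{(s,t):\lambda_sB\le t<B\}$.

Each case contributes density $1/(kB)$ on its region, so $(s,t)$ is uniform in $[k]\times(0,B)$.

Let $\mathcal E$ be the event $1/(\lambda_*B)\le t_0<B$. On $\mathcal E$ we have
$$|\theta_a|=c\,\|a\|_p\,\lambda_s^{1/p}\varphi(\lambda_st_0).$$
Outside $\mathcal E$, either $a_s=0$ or $t\notin[1/(\lambda_*B),\lambda_*B)$. So (6.1) gives $\|\theta_a\mathbf 1_{\mathcal E^c}\|_{L_p}=O(B^{-\gamma})$.

Carry out this construction for both $a$ and $a'$, using the same $t_0$. We get copies $\theta$ of $\theta_a$ and $\theta'$ of $\theta_{a'}$. By (6.1) and the choice of $\gamma$,
$$|\theta'|\,\mathbf 1_{\mathcal E}\le\frac Sq\,|\theta|,\qquad \|\theta'\mathbf 1_{\mathcal E^c}\|_{L_p}=O(B^{-\gamma}).$$

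**Step 3: Choosing the signs.** Conditionally on all previous choices, let $\theta^1,\dots,\theta^S$ be independent, with values $\pm|\theta|$ and mean $(q/S)\,\theta'\mathbf 1_{\mathcal E}$. The sign of $\theta'$ is symmetric given $|\theta|$, $|\theta'|$ and $\mathbf 1_{\mathcal E}$. Hence each $\theta^i$ has the law of $\theta_a$. Hoeffding's inequality, applied conditionally, gives
$$\Big\|\theta'\mathbf 1_{\mathcal E}-\frac1q\sum_i\theta^i\Big\|_{L_p}=O\Big(\frac{\sqrt S}{q}\,\|\theta\|_{L_p}\Big)=O(q^{-1/2})=O(B^{-\gamma}).$$
Together with Step 2 this proves (ii). ∎

### 6.2. Finding the copy of $F$

*Proof of Theorem 1.3.* Let $n$ be large, and put
$$B=n^{1/(12p)},\quad \tau=B^{-\gamma},\quad q=n^2,\quad J=n^5,\quad \ell_j=q^{j+1},\quad R=q^{2J+10}.$$
The grid $\mathcal G=\{-2R,\dots,2R\}^n\subset\ell_p^n$ has $\log|\mathcal G|\le n^7$. We show that
$$c_M(\mathcal G)\ge\tau^{-1/2}=n^{\gamma/(24p)}.$$
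The theorem then follows by taking $n=\lfloor(\log N)^{1/7}\rfloor$.

Suppose instead that $f:\mathcal G\to M$ has distortion at most $\alpha=\tau^{-1/2}$, normalized as in Section 2. Let $\pi:\mathbb R^n\to\mathcal G$ round each coordinate to a nearest allowed value, and put $d(x,y)=d_M(f(\pi x),f(\pi y))$. Then
$$d(x,y)\le\|x-y\|_p+n\ \ \text{on }\mathbb R^n,\qquad d(x,y)\ge\alpha^{-1}\|x-y\|_p-n\ \ \text{on }[-2R,2R]^n. \tag{6.2}$$
Write $\Delta_j(x,v)=d(x,x+\ell_jv)/\ell_j$. By (6.2), we have $\Delta_j(x,v)\le\|v\|_p+1/n$ and
$$|\Delta_j(x,v)-\Delta_j(x',v')|\le\|v-v'\|_p+\frac{2\|x-x'\|_p}{\ell_j}+\frac2n. \tag{6.3}$$

Let $\Theta_1,\dots,\Theta_n$ be independent copies of $\Theta$. Our random block embedding is the linear map
$$a\mapsto v_a=n^{-1/p}\big(\langle a,\Theta_i\rangle\big)_{i=1}^n .$$
For $a\in\mathcal A$, Lemma 6.1(i) gives $\|v_a\|_p\le n^{1/4}$, and hence $\Delta_j(x,v_a)^2\le n$.

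Let $X$ be uniform in $[-R,R]^n$ and independent of everything else. Comparing the laws one coordinate at a time shows that
$$\text{if }\|y\|_p\le n\ell_{2J},\text{ then the laws of }X+y\text{ and }X\text{ are within }n^{-16}\text{ in total variation.} \tag{6.4}$$

**Step 1: Choosing a scale.** Fix $x$, $v$ and $j<2J$. Let $t_s=\Delta_j(x+s\ell_jv,v)$ for $0\le s<q$, and let $\bar t$ be their mean. The triangle inequality gives $\Delta_{j+1}(x,v)\le\bar t$. Therefore
$$\big(t_0-\Delta_{j+1}(x,v)\big)^2\le2(t_0-\bar t)^2+2\big(\bar t^{\,2}-\Delta_{j+1}(x,v)^2\big)\le2q\Big(\frac1q\sum_st_s^2-\Delta_{j+1}(x,v)^2\Big).$$
Substitute $(x,v)=(X,v_a)$, take expectations, and use (6.4). Omitting the arguments $(X,v_a)$, we get
$$\mathbb E(\Delta_j-\Delta_{j+1})^2\le2q\big(\mathbb E\Delta_j^2-\mathbb E\Delta_{j+1}^2+n^{-15}\big).$$
The sum of the right-hand sides over $a\in\mathcal A$ and $0\le j<2J$ telescopes to $O(n^3)$. So there is an even $j\le 2J-2$ for which the terms $j$ and $j+1$ together contribute $O(n^{-2})$. Fix this $j$. Then
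$$\mathbb E\,|\Delta_i(X,v_a)-\Delta_{j+2}(X,v_a)|=O(1/n)\qquad(a\in\mathcal A,\ i\in\{j,j+1\}). \tag{6.5}$$

**Step 2: Concentration.** Fix $x$ and $a\in\mathcal A$, and view $\Delta_{j+2}(x,v_a)$ as a function of $(\Theta_1,\dots,\Theta_n)$. Consider the set where it is at most a median, and the set where it is at least that median. By Theorem 2.4, a random point lies within Hamming distance $n^{2/3}$ of both sets, except with probability $4e^{-n^{1/3}}$.

Changing at most $n^{2/3}$ of the $\Theta_i$ moves $v_a$ by $O(B^2n^{-1/(3p)})=O(B^{-2})$. By (6.3), the function is therefore within $O(\tau)$ of its median in $L_1$, and hence also of its mean
$$\Psi(x,a):=\mathbb E\,\Delta_{j+2}(x,v_a).$$
This holds uniformly in $x$.

Now let $(Y,v)$ be any random pair, independent of $X$, such that $v$ has the law of $v_a$ and $\|Y\|_p\le n\ell_{j+1}$. We claim that
$$\mathbb E\,|\Delta_i(X+Y,v)-\Psi(X,a)|=O(\tau)\qquad(i\in\{j,j+1\}). \tag{6.6}$$
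Indeed, by (6.4) and (6.5), replacing $\Delta_i(X+Y,v)$ with $\Delta_{j+2}(X+Y,v)$ costs $O(1/n)$. By (6.3), removing $Y$ then costs at most $4/n$. The concentration estimate finishes the claim.

**Step 3: Comparing two directions.** Let $a,a'\in\mathcal A$. Apply Lemma 6.1(ii) independently in each of the $n$ coordinates. This couples a copy $v'$ of $v_{a'}$ with copies $v^1,\dots,v^S$ of $v_a$, so that
$$\mathbb E\Big\|v'-\frac1q\sum_sv^s\Big\|_p=O(\tau).$$
Put $Y_s=\ell_j(v^1+\dots+v^{s-1})$. Since $S=O(q)$, we have $\|Y_s\|_p\le n\ell_{j+1}$. The triangle inequality and (6.2) give
$$\Delta_{j+1}(X,v')\le\frac1q\sum_{s=1}^S\Delta_j(X+Y_s,v^s)+\Big\|v'-\frac1q\sum_sv^s\Big\|_p+\frac1n .$$
Apply (6.6) to every $\Delta$ in this inequality. Since $\Psi=O(1)$, the rounding in the definition of $S$ is negligible, and we obtain
$$\mathbb E\Big(\frac{\Psi(X,a')}{\|a'\|_p}-(1+\varepsilon)\frac{\Psi(X,a)}{\|a\|_p}\Big)_+=O(\tau). \tag{6.7}$$

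**Step 4: The embedding.** Define $g:F\to M$ by $g(z)=f(\pi(X+\ell_jv_z))$. For distinct $z,z'\in F$, apply (6.6) with $Y=\ell_jv_z$ and $v=v_{z'-z}$. This gives
$$\mathbb E\,\big|\ell_j^{-1}d_M(g(z),g(z'))-\Psi(X,z'-z)\big|=O(\tau). \tag{6.8}$$
There are $O(1)$ error terms in (6.7) and (6.8), so for some outcome all of them are $O(\tau)$.

It remains to see that these errors are small compared with $\Psi$. The variable $\|v_a\|_p^p$ has mean $\|a\|_p^p$ and variance $O(B^{2p}/n)=o(1)$. Hence $\mathbb E\|v_a\|_p\ge\|a\|_p/2$ for large $n$. By (6.2),
$$\Psi(X,a)\ge\frac{\|a\|_p}{2\alpha}-\frac1n=\Omega(\sqrt\tau).$$
So for the chosen outcome, $g$ has distortion at most $1+\varepsilon+O(\sqrt\tau)$. For large $n$ this is less than $c_M(F)$, a contradiction. ∎

## 7. Metric embeddings of cubes into distorted subsets of $L_1$

*Proof of Theorem 1.2.* Call a metric space *cube-free* if it contains no copy of $Q_k$ of distortion at most $1+\varepsilon$.

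**Upper bound.** Take one representative of each isometry class of finite cube-free spaces of diameter at most $1$. Let $M$ be their disjoint union, with distance $1$ between points of different pieces.

The space $M$ is cube-free. Indeed, a copy of $Q_k$ of distortion at most $1+\varepsilon$ cannot lie in one piece, so one of its edges has length $1$. Its diagonals then have length at least $k/(1+\varepsilon)>1$, which exceeds the diameter of $M$.

Thus $M$ satisfies the second alternative of Theorem 1.1. Fix $0<\beta<1/2$. For large $\alpha$, put $N=\lfloor2^{\alpha^{1/\beta}}\rfloor+1$. Then $c_M(\mathcal D_N)>\alpha$. A cube-free image of $\mathcal D_N$ of distortion at most $\alpha$ would be a piece of $M$ after rescaling, so there is no such image. Hence $\mathrm{Host}(1+\varepsilon,\alpha,k)\le N$. Now let $\beta\to1/2$.

**Lower bound.** By [CNR24], there is $c>0$ such that, for large $\alpha$, every $X\subset L_1$ with $\log|X|\le c\alpha^2$ embeds into Hilbert space with distortion at most $\alpha$. Hilbert space is cube-free, because $c_{\ell_2}(Q_k)=\sqrt k>1+\varepsilon$ by [Enf69]. ∎

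## 8. Further questions

**Question 8.1 (The lower order term).** Does every metric space of nontrivial BMW type satisfy $\mathrm{Dist}_1(M,N)\ge c_0\sqrt{\log N}$ for some $c_0=c_0(M)>0$? Our argument loses a constant factor at each of its $k$ steps. A bound on $L$ in Proposition 3.2 would make the total loss explicit.

**Question 8.2 (The exponent for other $p$).** Fix $1<p<\infty$ with $p\ne2$. Can the exponent in Theorem 1.3 be chosen independently of $M$, as it can for $p=1$?
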